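\documentclass{article}
\usepackage{amssymb,amsfonts}

\def\newmathrm#1{\expandafter\newcommand\csname #1\endcsname{\mathrm{#1}}}
\newmathrm{SL}
\newmathrm{PSL}
\newmathrm{PGL}
\newmathrm{Sym}
\newmathrm{Fix}
\newmathrm{rk}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{claim}{Claim}[lemma]

\newcommand{\proof}{\smallskip\noindent {\it Proof\/}:\par}
\newcommand{\proofof}[1]{\smallskip\noindent {\it Proof of #1\/}:\par}
\newcommand{\qed}{\hfill{\vrule height 8pt depth .05pt width 5pt}\smallskip}

\begin{document}

\title{Ranked groups with a split $BN$-pair of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The rank axioms of Borovik and Poizat were introduced as a setting for
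the Algebraicity Conjecture of Cherlin and Zilber: an infinite simple
ranked group should be an algebraic group over an algebraically closed
field. Much is known about the model theoretic strength of these
axioms. The ranked groups are the groups of finite Morley rank
\cite{Po}, and Burdges and Cherlin proved that all ranked structures
are superstable \cite{BC1}. Less is known about their algebraic
strength, even when the group comes equipped with the main structural
feature of a simple algebraic group, a split $BN$-pair. In Tits rank at
least $2$ the group can be identified from its building
\cite{KTV,DHTV}. In Tits rank $1$ the building is a bare set, and the
problem has remained open.

A split $BN$-pair of rank $1$ is usually described as a {\it Moufang
set}. This is a set $X$ with at least three elements, together with
{\it root groups} $U_x\le\Sym(X)$ for $x\in X$, such that $U_x$ fixes
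$x$, acts regularly on $X-\{x\}$, and permutes the root groups by
conjugation. The {\it little projective group}
$G=\langle U_x:x\in X\rangle$ is doubly transitive, and the stabilizer
$H$ of two points in $G$ is the {\it Hua subgroup}. The Moufang set is
{\it proper} if $H\ne1$, that is, if $G$ is not sharply $2$-transitive.
It has {\it finite Morley rank} if $G$, its action, and the root groups
are definable in a ranked structure. The basic example is the
{\it projective line} over an algebraically closed field $K$, with
$G=\PSL_2(K)$ and the unipotent subgroups as root groups. We prove:

\begin{theorem}\label{main}
An infinite proper Moufang set of finite Morley rank is a projective
line if its root groups are nilpotent, or if they have no involutions.
More generally, this holds whenever every $2$-torus of a root group is
central in that root group.
\end{theorem}

Call a $BN$-pair {\it split} if $B$ is the semidirect product of a
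definable nilpotent normal subgroup with $\bigcap_{n\in N}B^n$.
Together with the known results in higher rank, our proof gives:

\begin{cor}\label{BN}
An infinite simple group of finite Morley rank with a definable split
$BN$-pair, irreducible and spherical, of any positive Tits rank, is an
algebraic group over an algebraically closed field.
\end{cor}

The earlier results in rank $1$ restrict the Hua subgroup or its
action. De Medts and Tent \cite{DT}, and Wiscons in characteristic $2$
\cite{Wi1}, treated abelian root groups with infinitely many
endomorphisms commuting with $H$. Further cases with abelian root
groups are in \cite{Wi2}. The closest predecessor of this paper is
\cite{Wi3}, where Wiscons considers Moufang sets of odd type which are
{\it hereditarily proper} (see Definition \ref{hp}). He identifies them
when $H$ is nilpotent, and also when the root groups are not simple and
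$H$ is an $L$-group, an inductive hypothesis on its simple sections.
The main step toward Theorem \ref{main} is to remove these
restrictions.

\begin{theorem}\label{hereditary}
Every infinite hereditarily proper Moufang set of finite Morley rank is
a projective line.
\end{theorem}

We do not classify all proper Moufang sets of finite Morley rank. An
example not covered here would have a noncentral $2$-torus in its root
groups, and would involve an infinite sharply $2$-transitive group. For
the state of the problem of sharply $2$-transitive groups see
\cite{Te}.

The difficulty in these theorems is that $H$, and in general the root
groups, might involve nonalgebraic simple groups. We avoid analyzing
such sections. As in the finite case \cite{HKS} and in \cite{Wi3}, we
argue by induction over the fixed sets of subgroups of $H$. The
induction supplies copies of $\SL_2$ or $\PSL_2$, and we compare their
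tori with the Sylow $2$-subgroups of $G$, using the torality theorem of
Burdges and Cherlin \cite{BC2}. This shows first that the root groups
are abelian, and then, in prime exponent, that $H$ has an infinite
center, at which point \cite{DT} applies.

Background is collected in \S2, and \S3 disposes of characteristic $2$.
The reduction to abelian root groups is in \S4, and Theorem
\ref{hereditary} is completed in \S5. In \S6 we treat central $2$-tori
by a direct computation, and deduce Theorem \ref{main} and Corollary
\ref{BN}.

Throughout, ``definable'' means interpretable with parameters in a
fixed ranked structure. Groups act on the right.

\section{Ranked groups and Moufang sets}

For a prime $p$, a {\it $p$-torus} is a divisible abelian $p$-group,
and a {\it $p$-unipotent} group is a definable connected nilpotent
$p$-group of bounded exponent. In a ranked group a $p$-torus is a
product of finitely many copies of $\Z(p^\infty)$, and their number is
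its {\it Pr\"ufer rank}. We write $d(S)$ for the smallest definable
subgroup containing $S$. The following can be found in \cite{BN} and
\cite[Chapter I]{ABC}.

\begin{fact}\label{basic}
Let $G$ be a group of finite Morley rank.
\begin{enumerate}
\item $G$ is connected if and only if it has degree $1$. Any family of
definable connected subgroups generates a definable connected subgroup.
\item A $p$-element of a definable quotient of $G$ lifts to a
$p$-element of $G$. If $G$ has no involutions, then every $g\in G$ has
a unique square root, and it lies in $d(g)$.
\item The Sylow $2$-subgroups of $G$ are conjugate. Each is a finite
extension of a central product of a $2$-unipotent group and a
$2$-torus. If $G$ has no nontrivial $2$-unipotent subgroup, then
neither does any definable section of $G$.
\item Let $i$ be a definable automorphism of $G$ of order $2$. If
$C_G(i)=1$ then $G$ is abelian and inverted by $i$. If $G$ has no
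involutions and $\Omega$ is the set of elements inverted by $i$, then
multiplication $C_G(i)\times\Omega\to G$ is a bijection. In that case,
if $G$ is connected then $C_G(i)$ and $\Omega$ have degree $1$.
\item If $G$ is connected and solvable, then $G'$ and all
$p$-unipotent subgroups of $G$ lie in the Fitting subgroup, which is
nilpotent.
\item An infinite field of finite Morley rank is algebraically closed
and has no proper infinite definable subring.
\end{enumerate}
\end{fact}

\begin{fact}\label{BBC} {\rm \cite{BBC}}
In a nontrivial connected group of finite Morley rank, every element
has an infinite centralizer, and the Sylow $2$-subgroups are trivial or
infinite.
\end{fact}

\begin{fact}\label{tori}
Let $G$ be a connected group of finite Morley rank.
\begin{enumerate}
\item {\rm \cite{Ch}} The maximal divisible abelian torsion subgroups
of $G$ are conjugate. If $T$ is a $p$-torus of $G$, then the union of
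the conjugates of $C_G(T)$ is generic in $G$.
\item {\rm \cite{BC2}} Suppose that $G$ has no nontrivial
$p$-unipotent subgroup. Then every $p$-element of $G$ lies in a
$p$-torus, and a $p$-element which centralizes a maximal $p$-torus
belongs to it.
\end{enumerate}
\end{fact}

We need two simple consequences. The second is a classical
factorization in the finite case.

\begin{lemma}\label{generic}
Let $G$ be a connected group acting definably and $k$-transitively on
$X$, where $k=1$ or $2$. Suppose that the stabilizer of $k$ distinct
points is infinite, and that each of its nontrivial elements has only
finitely many fixed points. Then every $2$-torus $T$ of $G$ fixes at
least $k$ points.
\end{lemma}
\proof
Consider the pairs $(g,\bar x)$, where $\bar x$ is a $k$-tuple of
distinct points fixed by $g\ne1$. They form a set of rank $\rk(G)$, and
its projection to $G$ has finite fibers. So the image is generic, and
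by Fact \ref{tori}(1) it contains an element $g$ centralizing a
conjugate of $T$. That conjugate permutes the finite set $\Fix(g)$, and
being divisible it acts trivially there.
\qed

\begin{lemma}\label{four}
Let a four-group $E=\{1,i_1,i_2,i_3\}$ act definably on a group $U$
without involutions. Then $U=C_U(i_1)C_U(i_3)C_U(i_2)$.
\end{lemma}
\proof
We work in $U\rtimes E$. Let $u\in U$ and $j=i_1^u$. By Fact
\ref{basic}(2), the group $d(ji_2)$ contains an involution $l\in i_3U$.
Both $j$ and $i_2$ invert $d(ji_2)$, so they commute with $l$. By
conjugacy of Sylow $2$-subgroups in $C_U(i_2)\langle i_3\rangle$, we
have $l=i_3^c$ with $c\in C_U(i_2)$. Then $j^{c^{-1}}$ commutes with
$i_3$, and in the same way it equals $i_1^{c'}$ with $c'\in C_U(i_3)$.
Hence $u\in C_U(i_1)c'c$.
\qed

From now on $(X,(U_x))$ is an infinite Moufang set of finite Morley
rank with little projective group $G$. We fix two points $0,\infty$ and
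put $U=U_\infty$ and $H=G_{0,\infty}$. Thus $G_\infty=U\rtimes H$. The
action of $H$ on $U$ by conjugation is equivalent to its action on
$X-\{\infty\}$, and in particular is faithful. For $1\ne a\in U$ there
is a unique element $\mu_a\in U_0aU_0$ interchanging $0$ and $\infty$.

\begin{lemma}\label{connected}
The groups $U$, $G$ and $H$ are connected. If $G$ has a regular normal
subgroup then $H=1$.
\end{lemma}
\proof
Nontrivial normal subgroups of a doubly transitive group are
transitive. So $G^\circ$ is transitive, and $X$ has degree $1$. Hence
$U$ is connected, and so is $G$. The generic subset
$G-G_\infty=UH\mu_aU$ of $G$ is in definable bijection with
$U\times H\times U$, so $H$ has degree $1$. Finally, if $N$ is a regular
normal subgroup, then $NU$ contains every root group. So $G=NU$ and
$G_\infty=U$.
\qed

For $S\subseteq H$ with $Y=\Fix(S)$ infinite, put
$$L_S=\langle C_{U_y}(S):y\in Y\rangle\le C_G(S).$$

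\begin{lemma}\label{sub}
The groups $C_{U_y}(S)$ make $Y$ a Moufang set of finite Morley rank.
The group $L_S$ is definable and connected, the kernel of its action on
$Y$ is central in it, and it contains $\mu_a$ for $1\ne a\in C_U(S)$.
\end{lemma}
\proof
If $y\in Y$ and $y',y''\in Y-\{y\}$, then the element of $U_y$ taking
$y'$ to $y''$ is unique, so it commutes with $S$. Thus $C_{U_y}(S)$ is
regular on $Y-\{y\}$, and we have a Moufang set. The definable group
$C_G(S)$ is doubly transitive on $Y$, so $Y$ has degree $1$ as in the
last proof. Hence the groups $C_{U_y}(S)$ are connected, and $L_S$ is
definable and connected. An element of $C_G(S)$ acting trivially on $Y$
centralizes each $C_{U_y}(S)$, by regularity. The last assertion
follows from the uniqueness of $\mu_a$.
\qed

\begin{defn}\label{hp}
The Moufang set is {\rm hereditarily proper} if for every
$S\subseteq H$ with $\Fix(S)$ infinite, including $S=\{1\}$, the
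Moufang set induced on $\Fix(S)$ is proper.
\end{defn}

This is all that we use of the condition in \cite{Wi3}, which concerns
arbitrary infinite definable root subgroups. It is inherited by the
Moufang sets $\Fix(S)$, since the fixed set in $\Fix(S)$ of a subset
$S'$ of $L_S\cap H$ is $\Fix(S\cup S')$.

\begin{fact}\label{abelian}
Suppose that the Moufang set is proper and that $U$ is abelian.
\begin{enumerate}
\item {\rm \cite{Se,DS}} Every $\mu_a$ is an involution, and $U$ is
torsion-free or of prime exponent.
\item {\rm \cite{Se,DT}} If $U$ has no involutions, and infinitely many
endomorphisms of $U$ commute with $H$, then the Moufang set is a
projective line.
\end{enumerate}
\end{fact}

These statements are proved in \cite{DS} and \cite{DT} for the class of
{\it special} Moufang sets, and Segev \cite{Se} proved that every
proper Moufang set with abelian root groups is special.

In a projective line the field $K$ and the identification of $X$ with
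$K\cup\{\infty\}$ are definable, as $U$ and $H$ provide the addition
and the multiplication. By a {\it diagonal map} we mean a map
$x\mapsto\lambda x$ with $\lambda\in K^\times$.

\begin{lemma}\label{linear}
A definable permutation of finite order of the projective line over $K$
which normalizes $\PSL_2(K)$ lies in $\PGL_2(K)=\PSL_2(K)$.
\end{lemma}
\proof
A permutation normalizing $\PSL_2(K)$ is semilinear. Here the
associated field automorphism is definable and of finite order. Its
fixed field is therefore infinite and definable, hence is $K$.
\qed

\section{Unipotent $2$-subgroups}

The classification of simple groups of even and mixed type has the
following consequence.

\begin{fact}\label{even} {\rm \cite[Main Theorem and Chapter II]{ABC}}
Let $G$ be a connected group of finite Morley rank with no nontrivial
solvable normal subgroup, and with a nontrivial $2$-unipotent subgroup.
Then $G=N\times C_G(N)$, where $N$ is a simple algebraic group over a
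definable algebraically closed field of characteristic $2$.
\end{fact}

\begin{prop}\label{char2}
If the Moufang set is proper and $G$ has a nontrivial $2$-unipotent
subgroup, then the Moufang set is a projective line.
\end{prop}
\proof
Two commuting transitive groups are regular. So by Lemma
\ref{connected}, every nontrivial normal subgroup of $G$ has trivial
centralizer. By Fact \ref{even}, $G$ is a simple algebraic group in
characteristic $2$.

Suppose that $U$ has no involutions. In positive characteristic, the
infinite simple definable sections of a linear group over a field of
finite Morley rank are algebraic \cite{Po2}, so they have involutions.
Hence $U$ is solvable. As it is connected and has no nontrivial
unipotent elements, its Zariski closure is a torus. The connected group
$H$ normalizes this torus and therefore centralizes it. This
contradicts $H\ne1$.

So $U$ contains an involution, which lies in a maximal unipotent
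subgroup $V$. The only fixed point of $V\cap G_\infty$ is $\infty$, so
$V\cap G_\infty$ is its own normalizer in the nilpotent group $V$. Thus
$V$ fixes $\infty$ and no other point. It follows that
$N_G(V)\le G_\infty$, so $G_\infty$ is parabolic. The only doubly
transitive action of a simple algebraic group on the cosets of a
parabolic subgroup is that of $\PSL_{m+1}$ on projective $m$-space
\cite{Kn}. Here the unipotent radical of $G_\infty$ is
self-centralizing, so it meets the normal subgroup $U$ nontrivially.
Each of its elements fixes a hyperplane pointwise. Therefore $m=1$, and
$U$ is the unipotent radical.
\qed

\section{Reduction to abelian root groups}

In this section and the next we suppose that Theorem \ref{hereditary}
is false, and we fix a counterexample with $\rk(X)$ minimal. By
Proposition \ref{char2}, $G$ has no nontrivial $2$-unipotent subgroup.
Let $T$ be a maximal $2$-torus of $H$, and let $r$ be its Pr\"ufer
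rank.

\begin{lemma}\label{lines}
Suppose that $S\subseteq H$ contains a nontrivial element and that
$\Fix(S)$ is infinite. Then $\Fix(S)$ is the projective line over a
field $K$ of characteristic different from $2$, the group $L_S$ is
$\SL_2(K)$ or $\PSL_2(K)$, and $L_S\cap H$ is its diagonal torus. In
particular $C_H(S)$ contains a $2$-torus acting nontrivially on
$\Fix(S)$.
\end{lemma}
\proof
The group $C_U(S)$ is a proper definable subgroup of the connected
group $U$, so $\rk(\Fix(S))<\rk(X)$. By minimality $\Fix(S)$ is a
projective line, and its characteristic is not $2$ by Fact
\ref{basic}(3). Since $[C_U(S),L_S\cap H]=C_U(S)$, the group $L_S$ is
perfect. A perfect central extension of finite Morley rank of a simple
algebraic group is algebraic \cite{AC}. The lemma follows.
\qed

\begin{lemma}\label{torus}
We have $T\ne1$ and $C_U(T)=1$, and $U$ has no involutions.
\end{lemma}
\proof
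If some nontrivial element of $H$ has infinitely many fixed points,
then $T\ne1$ by Lemma \ref{lines}. Otherwise Lemma \ref{generic} shows
that every $2$-torus of $G$ is conjugate into $H$. Now $H$ has index
$2$ in the setwise stabilizer of $\{0,\infty\}$, so $G$ contains an
involution, and hence a nontrivial $2$-torus by Fact \ref{BBC}. Again
$T\ne1$.

If $C_U(T)$ were infinite, Lemma \ref{lines} would give a $2$-torus in
$C_H(T)$ not contained in $T$. So $C_U(T)$ is finite.

If $U$ had an involution it would contain a nontrivial $2$-torus. By
conjugacy, every maximal $2$-torus of $G_\infty$ would then meet $U$ in
an infinite group. Applied to one containing $T$, this contradicts the
finiteness of $C_U(T)$. So $U$ has no involutions. Finally, $C_U(T)$ is
the centralizer of a finite subgroup of $T$, so it is connected by
repeated use of Fact \ref{basic}(4). Hence it is trivial.
\qed

Let $i\in T$ be an involution. Then $V_i=C_U(i)$ is connected. If it is
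trivial, then $i$ inverts $U$. Otherwise Lemma \ref{lines} applies to
$S=\{i\}$, and we call $V_i$ a {\it line}. In that case we use the
following notation:
\begin{itemize}
\item $Y_i=\Fix(i)$ and $L_i=L_{\{i\}}$;
\item $T_i\cong\Z(2^\infty)$ is the Sylow $2$-subgroup of $L_i\cap H$;
\item $S_i$ is the largest $2$-torus of $T$ acting trivially on $Y_i$;
\item $w_i=\mu_a\in L_i$, for some fixed nontrivial $a\in V_i$.
\end{itemize}
The element $w_i$ has order $4$ if $L_i$ is $\SL_2(K)$, and order $2$
if $L_i$ is $\PSL_2(K)$.

\begin{lemma}\label{reflection}
Let $V_i$ be a line.
\begin{enumerate}
\item $T$ acts on $Y_i$ by diagonal maps. We have $T=T_iS_i$, and $S_i$
has Pr\"ufer rank $r-1$. The element $w_i$ inverts $T_i$ and
centralizes $S_i$.
\item If a $2$-torus $R\le T$ acts nontrivially on $V_i$, then $V_i$
has no proper nontrivial definable $R$-invariant subgroup. This applies
to $R=T$.
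\end{enumerate}
\end{lemma}
\proof
The group $T$ normalizes $L_i$ and fixes $0$ and $\infty$, so it acts
by diagonal maps, by Lemma \ref{linear}. An automorphism of the perfect
group $L_i$ is determined by its effect on $L_i/Z(L_i)$. So $T$
centralizes $T_i$, and $T_i\le T$ by maximality. As $T_i$ induces all
diagonal maps of $2$-power order and $T$ is divisible, $T=T_iS_i$, and
$T_i\cap S_i$ is finite. The group $S_i$ acts trivially on $Y_i$, so it
centralizes $L_i$. This proves (1).

For (2), identify $V_i$ with the additive group of $K$. The divisible
group $R$ induces infinitely many scalars. The scalars preserving a
given definable $R$-invariant subgroup thus form an infinite definable
subring of $K$, which must be $K$.
\qed

\begin{prop}\label{rankone}
$r=1$.
\end{prop}
\proof
Suppose that $r\ge2$, and let $E=\{1,i_1,i_2,i_3\}$ be a four-group in
$T$. We write $V_n$, $S_n$, $w_n$, \dots\ for the objects attached to
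$i_n$. By Lemma \ref{four},
$$U=V_1V_3V_2 .$$
Each $V_n$ is a proper subgroup of $U$, so we may suppose that $V_1$
and $V_2$ are distinct lines. By Lemma \ref{reflection}(2) no line
properly contains another. Therefore:
$$\hbox{no involution of $T$ centralizes two distinct lines.}\eqno(*)$$
In particular $S_1\cap S_2=1$. Thus $2(r-1)\le r$, so $r=2$ and $E$
contains all the involutions of $T$.

\begin{claim}\label{moves}
If $V_m$ and $V_n$ are distinct lines, then $w_m$ does not centralize
$i_n$.
\end{claim}
\proof
If it does, then $w_m$ acts on $Y_n$ and normalizes $L_n$. It has
finite order and interchanges $0$ and $\infty$, so by Lemma
\ref{linear} it inverts every diagonal map of $Y_n$. But $w_m$
centralizes $S_m$, which by $(*)$ induces a nontrivial divisible group
of diagonal maps on $Y_n$. This is a contradiction.
\qed

\begin{claim}\label{commutative}
$U$ is abelian.
\end{claim}
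\proof
If $V_3=1$ then $i_3$ inverts $U$. So suppose that $V_3$ is a line. If
it were equal to $V_1$ or $V_2$, it would be centralized by $E$,
contrary to $(*)$. So the three lines are distinct. By $(*)$, for
$m\ne n$ the involution $i_m$ inverts $V_n$, and $S_m$ acts
nontrivially on $V_n$.

The element $w_m$ normalizes $T$ and centralizes $i_m$. By Claim
\ref{moves} it interchanges the other two involutions. Hence
$\sigma=w_1w_2$ is an element of $H$ which permutes $i_1,i_2,i_3$
cyclically, and likewise $V_1,V_2,V_3$. The three lines thus have the
same rank $k$, and $\rk(U)\le3k$. By Fact \ref{basic}(4), the set
$\Omega$ of elements of $U$ inverted by $i_1$ has degree $1$ and rank
at most $2k$.

We show that $V_1$ normalizes $V_2$ or $V_3$. Suppose not, and let
$n=2$ or $3$. The group $N_{V_1}(V_n)$ is $T$-invariant, hence trivial,
so the conjugates $V_n^v$ for $v\in V_1$ are distinct. Since $v$
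commutes with $i_1$ and $S_1$, these conjugates lie in $\Omega$, are
$S_1$-invariant, and have no proper nontrivial definable
$S_1$-invariant subgroups. So they meet pairwise trivially, and their
union has rank $2k$.

We obtain two subsets of $\Omega$ of rank $2k$, one for each value of
$n$. They have a nontrivial element in common. So a $V_1$-conjugate of
$V_2$ meets a $V_1$-conjugate of $V_3$ nontrivially, and by
$S_1$-invariance the two are equal. That is, $V_2^v=V_3$ for some
$v\in V_1$. Conjugating by $i_2$ gives $V_2^{v^{-1}}=V_3$. Then $v^2$
normalizes $V_2$, so $v=1$ and $V_2=V_3$, a contradiction.

So $V_1$ normalizes $V_n$, with $n=2$ or $3$. The group $V_nV_1d(T)$ is
connected and solvable, and its derived subgroup contains $V_nV_1$.
Hence $V_nV_1$ is nilpotent, and its center meets the normal subgroup
$V_n$ nontrivially. By Lemma \ref{reflection}(2), $V_1$ centralizes
$V_n$. Applying $\sigma$, we see that the three lines commute with each
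other.
\qed

Now $w_1$ is an involution, by Fact \ref{abelian}(1). So $L_1$ is
$\PSL_2(K)$ and acts faithfully on $Y_1$, and $T=T_1\times S_1$. As
$w_1$ inverts the first factor and centralizes the second, it
centralizes $E$. This contradicts Claim \ref{moves}.
\qed

\begin{prop}\label{sylow}
$T$ is a Sylow $2$-subgroup of $H$, and its involution $i$ inverts $U$.
In particular $U$ is abelian, and $i$ is the only involution of $H$.
\end{prop}
\proof
As $\Fix(T)=\{0,\infty\}$, any $2$-torus containing $T$ lies in $H$. So
$T$ is a maximal $2$-torus of $G$. Let $P$ be any Sylow $2$-subgroup of
$G$ containing $T$. Then $T$ is normal in $P$, and $C_P(T)=T$ by Fact
\ref{tori}(2). The only nontrivial automorphism of $\Z(2^\infty)$ of
finite order is inversion, so $[P:T]\le2$.

The group $P$ lies in the setwise stabilizer $N$ of $\{0,\infty\}$.
Since $N-H$ contains a $2$-element and the Sylow $2$-subgroups of $N$
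are conjugate, $P$ is not contained in $H$. Hence $P\cap H=T$, and $T$
is a Sylow $2$-subgroup of $H$.

Suppose that $i$ does not invert $U$, so that $V_i$ is a line. Then
$T=T_i$, so $i$ is an element of $L_i$ acting trivially on $Y_i$, and
$L_i$ is $\SL_2(K)$. The group $T\langle w_i\rangle$ is a Sylow
$2$-subgroup of $N$ whose only involution is $i$. So all involutions of
$N$ lie in $H$. However, $i$ interchanges some two points of $X$, and
by double transitivity a conjugate of $i$ interchanges $0$ and
$\infty$. This is a contradiction.

Thus $i$ inverts $U$. Every involution of $H$ is conjugate to $i$ in
$H$, so it also inverts $U$, and equals $i$ by faithfulness.
\qed

\section{Abelian root groups}

We continue with the minimal counterexample. If $U$ were torsion-free,
multiplication by integers would give infinitely many endomorphisms
commuting with $H$. So by Fact \ref{abelian}, $U$ has odd prime
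exponent $p$. Our aim is to show that $T$ is central in $H$.

\begin{fact}\label{wagner} {\rm \cite{Wa}}
In a field of finite Morley rank and positive characteristic, every
infinite definable multiplicative subgroup has nontrivial torsion.
\end{fact}

\begin{lemma}\label{torsion}
Every nontrivial definable abelian subgroup $A$ of $H$ has nontrivial
torsion.
\end{lemma}
\proof
Suppose that $A$ is torsion-free. Then all its definable quotients are
torsion-free, so it is connected. Take a maximal chain of definable
connected $A$-invariant subgroups of $U$. If $A$ acts nontrivially on
some factor, then Zilber's field theorem \cite[Theorem 9.1]{BN} embeds
an infinite quotient of $A$ definably in the multiplicative group of a
field of characteristic $p$. This contradicts Fact \ref{wagner}. So $A$
acts trivially on all factors. As it acts faithfully on $U$, it is a
$p$-group, again a contradiction.
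\qed

\begin{lemma}\label{odd}
If $y\in H$ has odd prime order $q$, then $C_H(y)$ contains a
nontrivial $2$-torus.
\end{lemma}
\proof
If $q=p$, then $(y-1)^p=0$ as an endomorphism of $U$. So $C_U(y)$ is
infinite, and Lemma \ref{lines} applies.

Let $q\ne p$. If $Q\le H$ is $q$-unipotent, then $UQ$ is nilpotent by
Fact \ref{basic}(5), so $Q$ centralizes $U$ and $Q=1$. By Fact
\ref{tori}(2), $y$ lies in a $q$-torus of $H$, and hence in a maximal
divisible abelian torsion subgroup of $H$. By Fact \ref{tori}(1), this
subgroup contains a conjugate of $T$.
\qed

\proofof{Theorem \ref{hereditary}}
Suppose that $T$ is not central in $H$. Choose a noncentral $t\in T$
with $t^2$ central. As $H$ is connected, the conjugacy class $t^H$ is
infinite. As $H$ has only one involution, there is $t'\in t^H$ such
that $x=t^{-1}t'$ satisfies $x^2\ne1$. From $t'^2=t^2\in Z(H)$ we get
$$x^t=t^{-2}t't=t'^{-1}t=x^{-1}.$$
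So $t$ inverts $d(x)$. The $2$-subgroups of $H$ are abelian, by
Proposition \ref{sylow}, so $d(x)$ has no element of order $4$. Hence
the squares in $d(x)$ form a nontrivial definable subgroup without
involutions. By Lemma \ref{torsion} it contains an element $y$ of odd
prime order, and $t$ inverts $y$.

By Lemma \ref{odd}, $C_H(y)$ contains a nontrivial $2$-torus $T'$. By
Propositions \ref{rankone} and \ref{sylow}, $T'$ is a Sylow
$2$-subgroup of $H$, and hence of $C_H(y)\langle t\rangle$. Within the
latter group, $t$ is therefore conjugate to an element of the normal
subgroup $C_H(y)$. So $t$ centralizes $y$, a contradiction.

Thus $T$ is central in $H$, and it provides infinitely many
endomorphisms of $U$ commuting with $H$. By Fact \ref{abelian}(2) our
counterexample is a projective line. This final contradiction proves
the theorem.
\qed

\section{Central $2$-tori}

We return to an arbitrary infinite Moufang set of finite Morley rank,
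not assumed to be proper.

\begin{lemma}\label{noinv}
If $G$ has no nontrivial $2$-unipotent subgroup and $U$ has no
nontrivial $2$-torus, then the Moufang set is hereditarily proper.
\end{lemma}
\proof
By Fact \ref{BBC}, $U$ has no involutions. Suppose that $S\subseteq H$,
that $Y=\Fix(S)$ is infinite, and that the group $\bar L$ induced by
$L_S$ on $Y$ is sharply $2$-transitive. Then $\bar L$ contains an
involution. It is connected and has no nontrivial $2$-unipotent
subgroup, so it contains a nontrivial $2$-torus. By Lemma \ref{generic}
with $k=1$, this torus fixes a point. But the point stabilizers in
$\bar L$ are isomorphic to $C_U(S)$, which has no involutions.
\qed

If $U$ does contain a $2$-torus, the situation resembles that of a
sharply $2$-transitive group of characteristic different from $2$. The
first two claims below are modelled on the standard treatment of
products of involutions in such groups \cite[Chapter 11]{BN}.

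\begin{prop}\label{central}
Suppose that $G$ has no nontrivial $2$-unipotent subgroup, that $U$
contains a nontrivial $2$-torus, and that all $2$-tori of $U$ are
central in $U$. Then $G$ has a regular abelian normal subgroup.
\end{prop}
\proof
The group $U$ has a largest $2$-torus $T_0$. It is normal in the
connected group $G_\infty=UH$ and has finitely many elements of each
order, so it is central in $G_\infty$. For $g\in T_0$ and $x\in X$ we
may therefore define $g_x=g^h$, where $h\in G$ is any element taking
$\infty$ to $x$. If $g\ne1$, then $x$ is the only fixed point of $g_x$.

Fix an involution $i\in T_0$, and put
$$\Theta=\{i\,i_x:x\ne\infty\}.$$
The elements of $\Theta$ are inverted by $i$, and $U$ acts regularly on
$\Theta$ by conjugation.

\begin{claim}\label{oddorder}
For $t\in\Theta$, the group $d(t)$ has no involutions.
\end{claim}
\proof
Every element of $d(t)$ has the form $s^2$ or $ts^2$ with $s\in d(t)$.
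So every element of $i\,d(t)$ is conjugate to $i$ or to $it$, and thus
has the form $i_y$. If $l\in d(t)$ and $l^2=1$, then $il=i_y$ commutes
with $i$. So $y=\infty$ and $l=1$.
\qed

\begin{claim}\label{quarter}
There is $z\in T_0$ with $z^2=i$ such that $t$ commutes with $t^z$ for
every $t\in\Theta$.
\end{claim}
\proof
The group $V=C_U(H)$ contains $T_0$, so $Y=\Fix(H)$ is infinite. Let
$L=L_H$. The kernel of the action of $L$ on $Y$ is $Z=L\cap H$, which
is central in $L$. Hence $\bar L=L/Z$ is sharply $2$-transitive on $Y$,
with point stabilizer isomorphic to $V$. Note that $i_y\in L$ for
$y\in Y$.

Let $t=i\,i_0$ and $A=C_{\bar L}(\bar t)$. This group is infinite by
Fact \ref{BBC}, and it is normalized by $i$. An element of $A$
centralized by $i$ is also centralized by $i_0$, so it fixes $\infty$
and $0$, and is trivial. Thus $A$ is abelian, is inverted by $i$, and
has no involutions.

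Let $1\ne a\in A$, and write $a=b^2$ with $b\in A$. Then $a$ is the
image of $i\,i_y$, where $y=\infty^b$, so $a=\bar t^{\,v}$ for a unique
$v\in V$. Now $A\le C_{\bar L}(a)=A^v$, and the two groups have the
same rank and degree. So $v$ normalizes $A$. We conclude that
$M=N_V(A)$ acts regularly on $A-\{1\}$. It follows that $A=A^\circ$,
and that $M$ is connected. As $i\in M$, Fact \ref{tori}(2) places $i$
in a $2$-torus of $M$, which lies in $T_0$. Choose $z$ in this torus
with $z^2=i$.

It remains to lift the commutativity of $A$ to $L$. Write $A$
additively. Commutators of preimages in $L$ give a biadditive map
$\beta:A\times A\to Z$. Since $M$ centralizes $z$ and $Z$, the function
$f(a)=\beta(a,a^z)$ is $M$-invariant, so it takes a constant value $c$
on the nonzero elements. The identity $f(2a)=f(a)^4$ gives $c^3=1$. The
identity $f(a+b)f(a-b)=f(a)^2f(b)^2$, with $a$, $b$ and $a\pm b$
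nonzero, gives $c^2=1$. So $c=1$, and $t$ commutes with $t^z$. The same
holds throughout $\Theta$, because $U$ centralizes $z$.
\qed

\begin{claim}\label{translations}
The elements of $\Theta$ commute with each other.
\end{claim}
\proof
For $t\in\Theta$ put $A_t=d(t)d(t^z)$. By the previous claims and Fact
\ref{basic}(2), this is an abelian group without involutions, inverted
by $i$ and normalized by $z$. As endomorphisms of $A_t$ we have
$(1+z)(1-z)=2$, so $1+z$ and $1-z$ are bijective. For $a\in A_t$,
$$i^a=i\,a^2\qquad\hbox{and}\qquad z^a=z\,a^{1-z}.$$

Let $y\ne\infty$, and let $b$ be the square root of $t=i\,i_y$ in
$A_t$. Then $i^b=i_y$, so $\infty^b=y$, and $z^{-1}z_y=b^{1-z}$ is
inverted by $i$. Conjugating, we find that
$$i_x\ \hbox{ inverts }\ z_x^{-1}z_y\qquad\hbox{for all $x,y\in X$.}$$

Now let $t,t'\in\Theta$. Choose $a\in A_t$ with $a^{1+z}=t$, and
$b\in A_{t'}$ with $b^{1-z}=t'$. Put $s=a^{1-z}$, $x=\infty^a$ and
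$y=\infty^b$. Then
$$z_x^{-1}z_y=s^{-1}t'=(is)(it').$$
This element is inverted by $i_x=i\,a^2$. It is a product of two
involutions, so it is also inverted by the first of them, $is$. Hence
it commutes with
$$(i\,a^2)(is)=a^{-2}s=a^{-1-z}=t^{-1}.$$
Since $t$ commutes with $s\in A_t$, it commutes with $t'$.
\qed

The abelian group $\langle\Theta\rangle$ is generated by all the
products $i_xi_y=(i\,i_x)^{-1}(i\,i_y)$. So it is normal in $G$, hence
transitive, and therefore regular.
\qed

\proofof{Theorem \ref{main}}
In a connected nilpotent group of finite Morley rank the $2$-tori are
central \cite[\S6.2]{BN}, so it is enough to prove the last statement.
By Proposition \ref{char2} we may suppose that $G$ has no nontrivial
$2$-unipotent subgroup. As the Moufang set is proper, Proposition
\ref{central} and Lemma \ref{connected} show that $U$ has no nontrivial
$2$-torus. By Lemma \ref{noinv} the Moufang set is hereditarily proper,
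and Theorem \ref{hereditary} applies.
\qed

\proofof{Corollary \ref{BN}}
In Tits rank at least $2$ the associated building is Moufang
\cite{DHTV}, and the group is then algebraic by \cite{KTV}. In Tits
rank $1$ the cosets of $B$ form a Moufang set with nilpotent root
groups, and by simplicity the given group is its little projective
group $G$. If $G$ has a nontrivial $2$-unipotent subgroup, it is
algebraic by Fact \ref{even}. Otherwise, since $G$ is simple,
Proposition \ref{central} shows that $U$ has no nontrivial $2$-torus.
Then $G\cong\PSL_2(K)$ by Lemma \ref{noinv} and Theorem
\ref{hereditary}.
\qed

\end{document}
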